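\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\h}{\mathrm{h}}

\begin{document}

\title[Perfect powers in multi-recurrences]{Perfect powers in products of linear recurrences\\ and in multi-recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a product of terms of linear recurrences with dominant roots is a $q$-th power, then $q$ is known to be bounded, provided that the indices are of comparable size. We remove this proviso. More generally, we prove an effective and nearly optimal lower bound for the distance from a multi-recurrence with dominant roots to a perfect power of large exponent. For simple multi-recurrences we go on to show that the non-degenerate perfect power values, of all exponents together, come from finitely many identities. For example, $(a^m-1)(b^n-1)=y^q$ has only finitely many solutions $(m,n,y,q)$ with $y,q\ge2$ when $a$ and $b$ are multiplicatively independent. Also, among the integers composed of given primes, only finitely many have a sum of divisors which is a perfect power.
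\end{abstract}

\maketitle

\section{Introduction}

This paper is about perfect powers among the values of linear recurrences which depend on several indices. Throughout, $\mathcal S$ is a fixed finite set of primes. In the equations below, $s$ is an unknown nonzero integer whose prime factors lie in $\mathcal S$, and $y$ and $q$ are unknown integers greater than $1$.

We first recall the case of one index. A linear recurrence of integers has the \emph{dominant root} $\alpha$ if it can be written as
\[
U_n=a\alpha^n+\sum_j p_j(n)\beta_j^n,\qquad a\ne0,\quad |\alpha|>1,\quad |\alpha|>|\beta_j|>0,
\]
with polynomials $p_j$. The equation $U_n=sy^q$ is treated in two steps. First, Baker's theory bounds $q$ as long as $U_n\neq a\alpha^n$. This goes back to Peth\H{o} \cite{Pe} and to Shorey and Stewart \cite{SS1,SS2}. Second, for fixed $q$ and simple characteristic roots, the Subspace Theorem shows that infinitely many solutions can only come from an identity. This is due to Corvaja and Zannier \cite{CZ1,CZ2}.

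The natural equation with several indices is
\begin{equation}\label{product}
U^{(1)}_{n_1}\cdots U^{(r)}_{n_r}=sy^q,
\end{equation}
where $U^{(i)}$ is a recurrence of integers with dominant term $a_i\alpha_i^n$. Kiss \cite{Ki} considered two factors with one index fixed. Brindza, Liptai and Szalay \cite{BLS} let two indices vary, provided that they are not too far apart. Their result was extended as follows.

\begin{prop}[Szalay \cite{Sz}]\label{szalay}
Let $0<\delta<1$. Assume that the left-hand side of \eqref{product} differs from $\prod a_i\alpha_i^{n_i}$ whenever all the indices exceed a given number. Then $q$ is effectively bounded for the solutions of \eqref{product} which satisfy
\begin{equation}\label{comparable}
\min_i n_i>\delta\max_i n_i .
\end{equation}
\end{prop}

A condition of type \eqref{comparable} is also needed in the theorems of Corvaja and Zannier in several variables \cite{CZ3}. The reason is the same for both steps. Suppose that $n_1$ is large but much smaller than $n_2$. Replacing $U^{(1)}_{n_1}$ by its dominant term causes too large an error, and keeping it as a coefficient makes the bounds depend on $n_1$. Particular equations have been handled without \eqref{comparable}. Walsh \cite{Wal} solved $(2^m-1)(3^n-1)=y^2$. Sums of at most five powers of one base are studied in \cite{BBM,CZ4,DNR}, where the $p$-adic structure of such sums is essential.

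We are thus led to the following problem.

\begin{prob}\label{mainproblem}
Assuming no relation among the sizes of the indices, treat equation \eqref{product} in two steps.
\begin{itemize}
\item[Step 1.] Bound $q$ effectively.
\item[Step 2.] Show that all but finitely many solutions come from identities.
\end{itemize}
\end{prob}

We carry out Step 1 in general, and Step 2 when the characteristic roots are simple. The product structure will play no role, so we work with \emph{multi-recurrences}
\begin{equation}\label{multi}
G(\n)=\sum_{l=0}^{L}c_l\prod_{i=1}^r n_i^{k_{li}}\alpha_{li}^{n_i},\qquad \n=(n_1,\dots,n_r)\in\Z_{\ge0}^r .
\end{equation}
Here the $c_l$ and $\alpha_{li}$ are nonzero algebraic numbers, the $k_{li}$ are nonnegative integers, and like terms have been collected. We call $G$ \emph{simple} if all the $k_{li}$ vanish. It is then defined on $\Z^r$.

We say that $G$ has \emph{dominant roots} $\alpha_1,\dots,\alpha_r$ if every $|\alpha_i|>1$, the term with $l=0$ is $c_0\prod\alpha_i^{n_i}$, and for all $l$ and $i$,
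\[
(k_{li},\alpha_{li})=(0,\alpha_i)\qquad\text{or}\qquad|\alpha_{li}|<|\alpha_i|.
\]
The left-hand side of \eqref{product} is an example. Another is the trace of $M_1^{n_1}\cdots M_r^{n_r}$, where the $M_i$ are nonsingular matrices of a common size at least $2$ with positive integer entries.

For $J\subset\{1,\dots,r\}$, let $G_J$ be the sum of those terms of \eqref{multi} in which $\alpha_{li}=\alpha_i$ for all $i\in J$. This is the leading part of $G$ when the indices in $J$ tend to infinity. Our main result is the following.

\begin{thm}\label{exponent}
Let $G$ be an integer-valued multi-recurrence with dominant roots. There is an effectively computable constant $C$, depending only on $G$ and $\mathcal S$, with the following property. If $q>C$ and
\begin{equation}\label{nondeg}
G_J(\n)\notin\{0,\,sy^q\}\quad\text{for every non-empty }J,
\end{equation}
then
\[
|G(\n)-sy^q|>|sy^q|^{\,1-(\log q)^C/q}.
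\]
In particular, $q\le C$ for every solution of $G(\n)=sy^q$ satisfying \eqref{nondeg}.
\end{thm}

The gaps between $q$-th powers show that the factor $(\log q)^C$ cannot be replaced by a constant less than $1$. For $r=1$, condition \eqref{nondeg} is the one recalled above. Neither half of it can be dropped, as one sees by putting $n_1=2$ in $(2^{n_1}-4)5^{n_2}+3^{n_2}$ and in $2^{n_1}3^{n_2}+2^{n_1}-4$.

Theorem \ref{exponent} settles Step 1 of Problem \ref{mainproblem}.

\begin{cor}\label{cor-product}
For the solutions of \eqref{product} with $U^{(i)}_{n_i}\ne a_i\alpha_i^{n_i}$ for all $i$, the exponent $q$ is bounded by an effectively computable constant depending only on $U^{(1)},\dots,U^{(r)}$ and $\mathcal S$.
\end{cor}

Our second result describes the solutions for all exponents together. By a \emph{coset} we mean a translate of a subgroup of $\Z^r$, possibly a single point. For simple $G$, a coset is \emph{$q$-special} if $G=R^q$ identically on it for some simple multi-recurrence $R$.

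\begin{thm}\label{structure}
Let $G$ be a simple integer-valued multi-recurrence with dominant roots. There are finitely many pairs $(\mathcal C_i,q_i)$, where $\mathcal C_i$ is a $q_i$-special coset, such that every solution of
\begin{equation}\label{main}
G(\n)=sy^q
\end{equation}
satisfying \eqref{nondeg} has $\n\in\mathcal C_i$ and $q=q_i$ for some $i$.
\end{thm}

The proof does not determine the cosets effectively. In concrete cases it is often easy to see that the special cosets containing a solution are points.

\begin{cor}\label{cor-binomials}
Let $a_1,\dots,a_r>1$ be pairwise multiplicatively independent integers, and let $b_1,\dots,b_r$ be nonzero integers. Then the equation
\[
(a_1^{n_1}+b_1)\cdots(a_r^{n_r}+b_r)=sy^q
\]
has only finitely many solutions $(n_1,\dots,n_r,s,y,q)$.
\end{cor}

This applies to perfect power values of the sum of divisors $\sigma(n)$, a topic which goes back to Fermat.

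\begin{cor}\label{cor-sigma}
Among the positive integers $n$ whose prime factors lie in a given finite set, only finitely many make $\sigma(n)$ a perfect power.
\end{cor}

Both theorems rest on one decomposition. After ordering the indices, we write $G(\n)$ as its dominant term times $r$ factors. The $i$-th factor has logarithmic height $O(n_i+1)$, and its distance from $1$ is exponentially small in $n_i$. Since the work of Shorey \cite{Sh}, it has been known that closeness to $1$ compensates for height in linear forms in logarithms. The usual estimates (cf.\ \cite{Wa}) measure this closeness by one parameter common to all the logarithms, and give no gain in our situation. We show that each factor can compensate for its own height, at its own scale. The closest precedent for the second step is \cite{CZ4}, where one factor of small height is handled by Pad\'e approximation.

The paper is arranged as follows. Section \ref{sec-tools} lists the results we quote. Section \ref{sec-logs} proves the required estimate for linear forms in logarithms, and Section \ref{sec-exponent} deduces Theorem \ref{exponent} and Corollary \ref{cor-product}. Section \ref{sec-roots} contains the approximation argument for a fixed exponent. Section \ref{sec-structure} proves Theorem \ref{structure} and the remaining corollaries. We end with two open problems.

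\section{Tools from transcendence theory and Diophantine approximation}\label{sec-tools}

Number fields are subfields of $\C$. For a number field $K$, we normalize the absolute values $\|\cdot\|_v$ so that the product formula holds and
\[
\h(x_1,\dots,x_t)=\sum_v\log\max\{1,\|x_1\|_v,\dots,\|x_t\|_v\}
\]
is the absolute logarithmic height. The height of a polynomial or of a linear equation is that of its tuple of coefficients. Liouville's inequality says that $\bigl|\log|x|\bigr|\le[K:\Q]\,\h(x)$ for $x\in K^*$.

The first tool is Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}, for a group embedded in a product of projective lines.

\begin{prop}\label{zero}
Let $\Sigma$ be a finite subset of $\C^w\times\C^*$ containing the neutral element, and let $D_1,\dots,D_{w+1}$ be positive integers. Suppose that a nonzero polynomial, of degree at most $D_j$ in the $j$-th coordinate, vanishes at all sums of $w+1$ elements of $\Sigma$, taken in the group law. Then there is a connected algebraic subgroup $H\ne\C^w\times\C^*$ such that
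\[
\#\bigl((\Sigma+H)/H\bigr)\ll_w\prod_{j\notin J}D_j
\]
for every set $J$ of $\dim H$ coordinates which are algebraically independent on $H$.
\end{prop}

To get this form, one bounds the degree polynomial of $H$ from below by its monomial $\prod_{j\in J}D_j$. The group $H$ is $W'\times\{1\}$ or $W'\times\C^*$ for a linear subspace $W'$ of $\C^w$.

We use Siegel's lemma in the following form (cf.\ \cite{BV}).

\begin{prop}\label{siegel}
Consider a homogeneous linear system over $K$ in $M\ge2$ unknowns, of rank at most $M/2$, in which each equation has height at most $B$. It has a solution over $K$ with one coordinate equal to $1$ and with height $\ll_K B+\log M$.
\end{prop}

Next is a standard consequence of the arithmetic product theorem of Faltings \cite{Fa}. It follows from the Corollary to Theorems 1 and 2 of Evertse \cite{Ev2}, on passing from a proper factor of the product variety to a hypersurface by means of its Chow form.

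\begin{prop}\label{productthm}
Let $Y_1,\dots,Y_t$ be blocks of variables, where $t\ge2$, and let $\sigma>0$. There is a constant $C$, depending only on $K$, $\sigma$ and the sizes of the blocks, with the following property. Let $d_1,\dots,d_t$ be positive integers with $d_b\ge Cd_{b+1}$ for $b<t$. Let $P\in K[Y_1,\dots,Y_t]$ be nonzero, of degree at most $d_b$ in $Y_b$. Let $\xi=(\xi_1,\dots,\xi_t)$ be a point over $K$ such that
\[
\partial^\tau P(\xi)=0\quad\text{whenever}\quad\sum_b|\tau_b|/d_b\le\sigma ,
\]
where $|\tau_b|$ is the total order of differentiation in $Y_b$. Then, for some $b$, the point $\xi_b$ is a zero of a nonzero $P_0\in K[Y_b]$ with
\[
\deg P_0\le C,\qquad d_b\,\h(P_0)\le C\bigl(\h(P)+d_1\bigr).
\]
\end{prop}

The following is obtained from \cite[Theorem 1]{Ev1} by clearing the denominators of the $a_i$.

\begin{prop}\label{units}
Let $\Gamma\subset K^*$ be a finitely generated group, and let $t\ge2$. There is $\epsilon>0$ such that only finitely many projective points $x=(a_1u_1:\dots:a_tu_t)$, with $a_i\in K^*$ and $u_i\in\Gamma$, satisfy all of the following conditions: $\sum a_iu_i=0$; no proper non-empty subsum vanishes; each $\h(a_i)$ is at most $\epsilon$ times the projective height of $x$.
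\end{prop}

Finally, we need a theorem of Laurent \cite{La1}.

\begin{prop}\label{laurent}
The zeros in $\Z^r$ of a simple multi-recurrence form a finite union of cosets.
\end{prop}

\section{Logarithms of numbers close to $1$ at different scales}\label{sec-logs}

The aim of this section is the following estimate. Only the largest height appears in it, in place of the product of the heights.

\begin{prop}\label{logs}
Let $K$ be a real number field, $k\ge1$ and $\kappa\ge1$. Let $\gamma_0,\dots,\gamma_k$ be positive elements of $K$, and let $e_0,\dots,e_k$ be real numbers such that
\begin{alignat*}{2}
&1\le e_i\le e_0,\quad \h(\gamma_i)\le\kappa e_i&\qquad&(0\le i\le k),\\
&|\log\gamma_i|\le\kappa\exp(-e_i)&&(1\le i\le k).
\end{alignat*}
Let $q\ge3$ and $b_1,\dots,b_k$ be integers with $|b_i|\le q$. If
\[
\Lambda=q\log\gamma_0-\sum_{i=1}^kb_i\log\gamma_i
\]
is nonzero, then $\log|\Lambda|\ge-(\log q)^{C}e_0$, where $C$ is effectively computable in terms of $k$, $\kappa$ and $[K:\Q]$.
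\end{prop}

The proof uses Schneider's method with Laurent's interpolation determinants \cite{La2}. The device of passing to a minimal obstructing subspace is also standard (cf.\ \cite{Wa}). What matters here is that the degree in the $i$-th additive variable is taken inversely proportional to $e_i$.

In this section, implied constants are effective and depend only on $k$, $\kappa$ and $[K:\Q]$. We may assume that $e_1\le\dots\le e_k$. Let $c$ be sufficiently large in terms of the implied constants, and put
\begin{gather*}
Q=\lceil c\log q\rceil,\qquad S=Q^{k+1},\qquad V=S^{4k+3}e_0,\\
T_i=\Bigl\lceil\frac{V}{Qe_i}\Bigr\rceil\quad(1\le i\le k),\qquad L_i=\frac{V}{S^2e_i}\quad(0\le i\le k).
\end{gather*}
Then
\begin{equation}\label{sizes}
1\le L_0\le L_i\le T_i/S,\qquad T_i\le V/e_i\qquad(1\le i\le k).
\end{equation}
It is enough to derive a contradiction from the assumption
\begin{equation}\label{small}
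0<|\Lambda|<\exp(-2V).
\end{equation}

For $l=(l_0,\dots,l_k)\in\Z^{k+1}$, define
\[
x_i(l)=ql_i+b_il_0,\qquad x(l)=(x_1(l),\dots,x_k(l)),\qquad\chi(l)=\gamma_0^{l_0}\cdots\gamma_k^{l_k}.
\]
These are related by
\begin{equation}\label{relation}
\sum_{i=0}^kl_i\log\gamma_i=\frac1q\sum_{i=1}^kx_i(l)\log\gamma_i+\frac{l_0\Lambda}{q}.
\end{equation}
Let $\mathcal B(u)$ be the set of $l\in\Z^{k+1}$ with $|l_i|\le uL_i$ for all $i$, and put $\mathcal B=\mathcal B((k+1)2^k)$. For $l\in\mathcal B$ we have
\begin{equation}\label{box}
|x_i(l)|\ll qL_i,\qquad \h(\chi(l))\ll V/S^2 .
\end{equation}

Let $W$ be a linear subspace of $\C^k$. Let $I(W)$ be the set of $i$ for which the $i$-th coordinate on $W$ is not a linear combination of the earlier ones. The coordinates in $I(W)$ identify $W$ with $\C^{\dim W}$, and $I(W')\subset I(W)$ whenever $W'\subset W$. Put
\[
T(W)=\prod_{i\in I(W)}T_i,\qquad\Sigma(W)=\{\,l\in\mathcal B(2^{k-\dim W}):x(l)\in W\,\}.
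\]
We call $W$ \emph{rich} if $\#\Sigma(W)>S^{2\dim W}T(W)$.

\begin{lem}\label{rich}
The space $\C^k$ is rich, and the space $\{0\}$ is not.
\end{lem}

\begin{proof}
By \eqref{sizes},
\[
\#\mathcal B(1)\ge L_0\cdots L_k=S^{2k+1}\prod_{i=1}^k\frac V{e_i}>S^{2k}\,T(\C^k).
\]
Suppose that $l\in\mathcal B$ is nonzero and $x(l)=0$. Then $l_0\ne0$, so \eqref{small} and \eqref{relation} give $0<|\chi(l)-1|<\exp(-V)$. By \eqref{box}, this contradicts Liouville's inequality. Hence $\#\Sigma(\{0\})=1$.
\end{proof}

Fix a rich subspace $W$ of least dimension. Write $w=\dim W\ge1$ and $I=I(W)$, and put $x_I=(x_i)_{i\in I}$.

\begin{lem}\label{nonvanishing}
No nonzero polynomial in the $X_i$ $(i\in I)$ and $Y$, of degree at most $T_i$ in $X_i$ and at most $S$ in $Y$, vanishes at $(x_I(l),\chi(l))$ for all $l\in\mathcal B$ with $x(l)\in W$.
\end{lem}

\begin{proof}
Suppose that there is such a polynomial. Apply Proposition \ref{zero} to the image of $\Sigma(W)$ in $W\times\C^*$. We obtain a proper subgroup $H$, equal to $W'\times\{1\}$ or $W'\times\C^*$, such that this image meets only $O(S\,T(W)/T(W'))$ classes modulo $H$. As $W$ is rich and $S$ is large, some subset $\Sigma'\subset\Sigma(W)$ with
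\begin{equation}\label{class}
\#\Sigma'>S^{2w-2}\,T(W')
\end{equation}
is mapped into a single class.

If $W'\ne W$, subtracting one element of $\Sigma'$ from all of them gives a subset of $\Sigma(W')$. Then $W'$ is rich by \eqref{class}, contrary to the choice of $W$.

Hence $H=W\times\{1\}$, and $\chi$ is constant on $\Sigma'$. The differences of elements of $\Sigma'$ lie in the $\Q$-vector space
\[
M=\Bigl\{\,l\in\Q^{k+1}:x(l)\in W,\ \sum_{i=0}^kl_i\log\gamma_i=0\,\Bigr\}.
\]
Since $\Lambda\ne0$, relation \eqref{relation} shows that $x_I$ is injective on $M$. Thus $\dim M\le w$, and the $w+1$ coordinates $l_0$ and $l_i$ $(i\in I)$ separate the points of $M$. Some $w$ of these coordinates therefore already do so. By \eqref{sizes}, for each $i\in I$, both $l_0$ and $l_i$ take at most $T_i$ values on $\mathcal B$. It follows that $\#\Sigma'\le T(W)$, which contradicts \eqref{class}.
\end{proof}

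\begin{proof}[Proof of Proposition \ref{logs}]
Consider the matrix with entries
\[
\chi(l)^u\prod_{i\in I}\binom{x_i(l)}{t_i}.
\]
Its rows are indexed by the $l\in\mathcal B$ with $x(l)\in W$, and its columns by the integers $0\le u\le S$ and $0\le t_i\le T_i$. By Lemma \ref{nonvanishing}, it has a nonzero minor $\Delta$ of order
\[
\mathcal N=(S+1)\prod_{i\in I}(T_i+1).
\]
Note that $\log\mathcal N\ll\log V\ll V/c$.

By \eqref{sizes} and \eqref{box}, we have $|x_i(l)|\le qT_i$. The product of the binomial coefficients is therefore an integer of absolute value at most $q^{O(\sum T_i)}=\exp(O(V/c))$. Thus $\Delta$ is the value at $(\gamma_0,\dots,\gamma_k)$ of a Laurent polynomial over $\Z$, of length $\exp(O(\mathcal NV/c))$ and of degree $O(\mathcal NSL_i)$ in $\gamma_i^{\pm1}$. This gives $\h(\Delta)\ll\mathcal NV/c$, and hence
\begin{equation}\label{lower}
\log|\Delta|\ge-O(\mathcal NV/c).
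\end{equation}

For an upper bound, put $z_i=u\,x_i(l)(\log\gamma_i)/q$, so that $|z_i|\ll(V/S)\exp(-e_i)$. By \eqref{small} and \eqref{relation},
\[
\chi(l)^u=\exp(z_1+\dots+z_k)\bigl(1+O(\exp(-V))\bigr).
\]
Expand the exponential in the monomials $z_1^{\nu_1}\cdots z_k^{\nu_k}$. Those with $\sum\nu_ie_i>V$ contribute at most $\exp(-V+O(V/S))$ in total. The others form a polynomial in $x(l)$ of weighted degree at most $V$, where $x_i$ has weight $e_i$.

On $W$, each coordinate $x_i$ is a linear combination of coordinates $x_j$ with $j\in I$ and $e_j\le e_i$. So our polynomial agrees on $W$ with a polynomial in $x_I$ of weighted degree at most $V$. Its degree in $x_i$ is at most $V/e_i\le QT_i$.

Each column is therefore the sum of two vectors. The first consists of the values of a polynomial in $x_I$ of degree at most $(Q+1)T_i$ in $x_i$, and its entries are at most $\exp(O(V/c))$ in absolute value. The entries of the second are at most $\exp(-V+O(V/c))$. The vectors of the first kind span a space of dimension at most
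\[
(Q+1)^k\prod_{i\in I}(T_i+1)\le\mathcal N/2 .
\]
When $\Delta$ is expanded by multilinearity, every nonzero term thus contains at least $\mathcal N/2$ vectors of the second kind. Hence
\[
\log|\Delta|\le-\mathcal NV/2+O(\mathcal NV/c).
\]
For large $c$ this contradicts \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{exponent}}\label{sec-exponent}

In this section, implied constants are effective and depend only on $G$ and $\mathcal S$. The representation \eqref{multi} is unique and $G$ is real-valued, so complex conjugation permutes its terms. It follows that $c_0$, the $\alpha_i$ and the values of all the $G_J$ lie in one real number field $K$.

After renumbering, we may assume that $n_1\le\dots\le n_r$. Put $n_0=0$ and
\begin{equation}\label{Ai}
A_i=\frac{G_{\{i+1,\dots,r\}}(\n)}{c_0\alpha_1^{n_1}\cdots\alpha_r^{n_r}}\qquad(0\le i\le r).
\end{equation}
Then $A_0=1$, the numerator of $A_r$ is $G(\n)$, and $A_i$ depends only on $n_1,\dots,n_i$. Every term of $A_i-A_{i-1}$ has $|\alpha_{li}|<|\alpha_i|$. So there is a constant $\delta\in(0,1)$ such that
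\begin{equation}\label{steps}
|A_i-A_{i-1}|\ll\exp(-\delta n_i),\qquad\h(A_i)\ll n_i+1 .
\end{equation}

\begin{lem}\label{factors}
Assume that $A_1,\dots,A_r$ are nonzero. Then $1\ll|A_i|\ll1$, and the numbers $\beta_i=|A_i/A_{i-1}|$ satisfy
\[
|\log\beta_i|\ll\exp(-\delta n_i),\qquad\h(\beta_i)\ll n_i+1 .
\]
\end{lem}

\begin{proof}
By \eqref{steps}, it suffices to prove $|A_i|\gg1$. We use induction on $i$. If $n_i$ exceeds a suitable constant, then $|A_i|\ge|A_{i-1}|/2$. Otherwise $A_i$ is a nonzero element of $K$ of bounded height.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
Put $H=\log|sy^q|$, so that $H\ge q\log2$. Let $C\ge3$ be a constant to be chosen. The implied constants will not depend on it. Suppose that $q>C$, that \eqref{nondeg} holds, and that
\[
\Bigl|\frac{G(\n)}{sy^q}-1\Bigr|\le\epsilon,\qquad\text{where}\quad\epsilon=\exp\bigl(-(\log q)^CH/q\bigr)\le\tfrac12 .
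\]
Then $G(\n)\ne0$, and Lemma \ref{factors} applies. It gives $H=\sum n_i\log|\alpha_i|+O(1)$, whence
\begin{equation}\label{Hsize}
n_r\ll H\ll n_r+1 .
\end{equation}

For $0\le j<r$, put $\omega_j=sy^q/G_{\{j+1,\dots,r\}}(\n)$. This is a real number different from $1$. Since $\omega_j=(sy^q/G(\n))(A_r/A_j)$, we have
\begin{equation}\label{upper}
|\omega_j-1|\ll\epsilon+\exp(-\delta n_{j+1}).
\end{equation}

We now bound the same quantity from below. Write $|s|=\prod_{p\in\mathcal S}p^{m_p}$. Let $m_p'$ and $n_i'$ be the remainders of $m_p$ and $n_i$ on division by $q$, and put
\[
\gamma_0=y\prod_{p\in\mathcal S}p^{\lfloor m_p/q\rfloor}\prod_{i=1}^r|\alpha_i|^{-\lfloor n_i/q\rfloor}.
\]
Then $\h(\gamma_0)\ll H/q$ by \eqref{Hsize}, and
\[
\log|\omega_j|=q\log\gamma_0+\sum_{p\in\mathcal S}m_p'\log p-\sum_{i=1}^rn_i'\log|\alpha_i|-\log|c_0|-\sum_{i=1}^j\log\beta_i .
\]
For $0\le j\le r$, put $M_j=n_j+2H/q$, so that $M_j\ge n_j+1$. If $\omega_j>0$, we apply Proposition \ref{logs} with $e_0=M_j$. To the fixed numbers $p$, $|\alpha_i|$ and $|c_0|$ we attach the parameter $1$, and to $\beta_i$ the parameter $1+\delta n_i$. By Lemma \ref{factors}, the hypotheses hold with $\kappa\ll1$. We obtain
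\[
|\omega_j-1|\gg\exp\bigl(-(\log q)^{C_1}M_j\bigr)
\]
with $C_1\ll1$. The same inequality is trivial if $\omega_j<0$.

Comparison with \eqref{upper} gives a constant $C_2\ll1$ such that
\[
\min\{M_{j+1},\,(\log q)^CM_0\}\le(\log q)^{C_2}M_j\qquad(0\le j<r).
\]
Take $C>rC_2$. Induction on $j$ then shows that $M_j\le(\log q)^{jC_2}M_0$ for all $j\le r$. By \eqref{Hsize},
\[
H\ll M_r\le2(\log q)^{rC_2}H/q .
\]
Hence $q\ll1$, which contradicts $q>C$ once $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-product}]
Let $\mathcal S'$ be a finite set of primes outside which all the $a_i$ and $\alpha_i$ are units. Given a solution, let $J_0$ be the set of $i$ for which $U^{(i)}_{n_i}$ is composed of primes in $\mathcal S'$. For such $i$, the number $U^{(i)}_{n_i}/(a_i\alpha_i^{n_i})$ is a product of fixed algebraic numbers with exponents $O(n_i+1)$. It differs from $1$ by a nonzero amount which is exponentially small in $n_i$. Baker's theorem therefore bounds $n_i$ effectively, as in \cite{St}.

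We may thus fix $J_0$ and the indices in it. If $J_0=\{1,\dots,r\}$, then $q$ is clearly bounded. Otherwise, let $G$ be the left-hand side of \eqref{product} as a function of the remaining indices. None of its leading parts vanishes at our solution. An equality $G_J(\n)=G(\n)$ would mean that $\prod_{i\in J}U^{(i)}_{n_i}=\prod_{i\in J}a_i\alpha_i^{n_i}$. This forces $J\subset J_0$, which is impossible for a non-empty set of remaining indices. So \eqref{nondeg} holds, and Theorem \ref{exponent} applies.
\end{proof}

\section{Roots of polynomials at points of very different heights}\label{sec-roots}

Fix a number field $K$, a finitely generated group $\Gamma\subset K^*$, and integers $q\ge2$, $\ell\ge1$ and $k_1,\dots,k_\ell\ge1$. Let $X_a$ be a block of $k_a$ variables. We consider an infinite sequence, each term of which consists of the following data for $1\le a\le\ell$:
\begin{itemize}
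\item a real number $N_a\ge1$;
\item a point $\xi_a\in\Gamma^{k_a}$;
\item a polynomial $g_a\in K[X_a]$ with constant term $1$.
\end{itemize}
The position in the sequence is omitted from the notation. We assume that the following hold along the sequence.
\begin{itemize}
\item[(a)] $N_1\to\infty$, and $N_{a+1}/N_a\to\infty$ for $a<\ell$.
\item[(b)] The degree of $g_a$ is bounded, and $\h(g_a)=o(N_a)$.
\item[(c)] Every coordinate of $\xi_a$ has height $O(N_a)$ and absolute value at most $\exp(-\delta N_a)$, for a fixed $\delta>0$.
\item[(d)] $\liminf\h(\xi_a^{\mathbf e})/N_a>0$ for every fixed nonzero $\mathbf e\in\Z^{k_a}$.
\end{itemize}
Write $X=(X_1,\dots,X_\ell)$ and $\xi=(\xi_1,\dots,\xi_\ell)$, and let
\[
\rho=(g_1\cdots g_\ell)^{1/q}\in K[[X]]
\]
be the root with constant term $1$. By (b) and (c), after discarding finitely many terms, we may assume that $\rho$ converges at $\xi$.

\begin{prop}\label{roots}
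Assume that $\rho(\xi)\in K$ for every term of the sequence. Then $\rho$ is a polynomial for all but finitely many terms.
\end{prop}

The proof follows the method of Roth and Ridout. It uses filtrations and the law of large numbers in the manner of Faltings and W\"ustholz \cite{FW}. Each term of the sequence contributes $\ell$ blocks of variables to the auxiliary function, and not just one. We need two lemmas.

\begin{lem}\label{generic}
For every $C$ there is $\eta_0>0$ with the following property. For all but finitely many terms, and for every $a$, no nonzero $P_0\in K[X_a]$ with $\deg P_0\le C$ and $\h(P_0)\le\eta_0N_a$ vanishes at $\xi_a$.
\end{lem}

\begin{proof}
Otherwise, for some $a$, there are such polynomials with $\h(P_0)=o(N_a)$ along a subsequence. Take a minimal vanishing subsum $\sum_{\mathbf e\in E}p_{\mathbf e}\xi_a^{\mathbf e}$ of the nonzero terms of $P_0(\xi_a)$. We may assume that $E$ is fixed, and it has at least two elements. By (d), the projective point $(p_{\mathbf e}\xi_a^{\mathbf e})_{\mathbf e\in E}$ has height $\gg N_a$. This contradicts Proposition \ref{units}.
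\end{proof}

\begin{lem}\label{taylor}
Let $g$ be a polynomial over $K$ with constant term $1$, of bounded degree in a bounded number of variables. The tuple of all coefficients of $g^{1/q}$ of total degree at most $T$ has height $O(T(\h(g)+1))$.
\end{lem}

\begin{proof}
These coefficients are those of $\sum_{u\le T}\binom{1/q}{u}(g-1)^u$. It remains to note that $q^{2u}\binom{1/q}{u}\in\Z$ and $\bigl|\binom{1/q}{u}\bigr|\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{roots}]
Passing to a subsequence, suppose that $\rho$ is never a polynomial. Since $\rho$ is integral over $\C[X]$, it then does not lie in $\C(X)$.

\smallskip\noindent{\bf Step 1.} {\it The mean order of vanishing for one term.}

Let $D\ge\max_aN_a$ and $d_a=\lceil D/N_a\rceil$. Let $\mathbf d$ be the exponent vector whose entries in the block $X_a$ all equal $d_a$. Let $\mathcal P$ be the set of integer vectors $\mathbf e$ with $0\le\mathbf e\le2\mathbf d$ componentwise. The series $X^{\mathbf e}$ and $X^{\mathbf e}\rho$ with $\mathbf e\in\mathcal P$ are linearly independent over $\C$. Let $\mathcal V$ be their span over $K$.

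Give $X^{\mathbf e}$ the weight $w(\mathbf e)=-\log|\xi^{\mathbf e}|$. The \emph{order} of a power series is the least weight of a monomial occurring in it. By (c), the $d_a$-th power of each variable of $X_a$ has weight between $c_1D$ and $c_2D$. Here $c_1,c_2>0$ are independent of the term and of $D$.

Let $\phi(t)$ be the codimension in $\mathcal V$ of the subspace of elements of order at least $t$, divided by $\dim\mathcal V=2\,\#\mathcal P$. Let $\pi(t)$ be the proportion of $\mathbf e\in\mathcal P$ with $w(\mathbf e)<t$. Both $X^{\mathbf e}$ and $X^{\mathbf e}\rho$ have order $w(\mathbf e)$, so $\phi(t)\le\pi(t)$ for all $t$.

If $t\le2c_1D$, every $\mathbf e\ge0$ of weight less than $t$ lies in $\mathcal P$. Having order at least $t$ then amounts to $\pi(t)\,\#\mathcal P$ linear conditions, so that $\phi(t)\le\pi(t)/2$. Moreover, $\pi(t)\gg1$ for $t\ge c_1D$.

Choose a basis of $\mathcal V$ adapted to the filtration by order, and truncate the orders of its elements at $2w(\mathbf d)$. The mean of the truncated orders is
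\begin{align*}
\int_0^{2w(\mathbf d)}(1-\phi(t))\,dt&\ge\int_0^{2w(\mathbf d)}(1-\pi(t))\,dt+\frac12\int_{c_1D}^{2c_1D}\pi(t)\,dt\\
&\ge w(\mathbf d)+4\epsilon D ,
\end{align*}
where $\epsilon>0$ is independent of the term and of $D$.

\smallskip\noindent{\bf Step 2.} {\it Several terms.}

Take $m$ terms of the sequence, each with its own variables, and use the same $D$ for all. From now on, $X$, $\xi$, $\mathbf d$, $\mathcal P$ and $w$ refer to all these variables together. Let $\rho_1,\dots,\rho_m$ be the $m$ series, and let $\mathcal V$ now be the tensor product of the $m$ spaces. It has the basis
\[
X^{\mathbf e}\rho^{\mathbf j}=X^{\mathbf e}\rho_1^{j_1}\cdots\rho_m^{j_m}\qquad(\mathbf e\in\mathcal P,\ \mathbf j\in\{0,1\}^m),
\]
and these series are linearly independent over $\C$.

Let $\mathcal M$ be a finite set of places of $K$, containing the Archimedean ones, outside which $\Gamma$ consists of units. Let $v_0$ be the place given by $K\subset\C$, and write $\|x\|_{v_0}=|x|^\mu$. If $m\ge2$ is large enough, independently of the terms and of $D$, then the following hold.
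\begin{itemize}
\item[(i)] The elements of order at least $\Theta=w(\mathbf d)+3\epsilon mD$ form a subspace of $\mathcal V$ of codimension at most $\frac14\dim\mathcal V$.
\item[(ii)] At least three quarters of the $\mathbf e\in\mathcal P$ satisfy
\begin{equation}\label{balanced}
\log\|\xi^{\mathbf e-\mathbf d}\|_v\le\frac{\mu\epsilon mD}{\#\mathcal M}\qquad\text{for all }v\in\mathcal M .
\end{equation}
\end{itemize}
Both follow from Chebyshev's inequality for a sum of $m$ independent random variables of size $O(D)$. For (i), use the products of the bases of Step 1 and their truncated orders. For (ii), the variables have mean zero, because $\mathbf d$ is the centre of $\mathcal P$.

Fix such an $m$, and let $\eta>0$ be small. Number the $m\ell$ blocks of variables consecutively by $b$, and write $N_b,d_b,g_b,\xi_b$ for their data. By (a) and (b), we can choose the $m$ terms arbitrarily far out in the sequence, and then choose $D$, so that
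\[
1\le\eta N_1,\qquad N_b\le\eta N_{b+1},\qquad N_{m\ell}\le\eta D,\qquad\h(g_b)\le\eta N_b .
\]
Implied constants may now depend on $m$, but not on $\eta$, on the chosen terms or on $D$. We have
\begin{equation}\label{negligible}
d_b\bigl(\h(g_b)+1\bigr)\ll\eta D,\qquad\log\dim\mathcal V\ll\eta D,\qquad d_{b+1}\le2\eta d_b .
\end{equation}

\smallskip\noindent{\bf Step 3.} {\it The auxiliary function.}

We look for
\[
\Phi=\sum p_{\mathbf e,\mathbf j}\,X^{\mathbf e}\rho^{\mathbf j}\in\mathcal V
\]
of order at least $\Theta$, in which only vectors $\mathbf e$ satisfying \eqref{balanced} occur. By (i) and (ii), this is a linear system of rank at most $\frac14\dim\mathcal V$ in at least $\frac34\dim\mathcal V$ unknowns.

There is one equation for each monomial of weight less than $\Theta$, and such a monomial has degree $O(d_b)$ in the block $b$. By Lemma \ref{taylor} and \eqref{negligible}, each equation has height $O(\eta D)$. Proposition \ref{siegel} gives a nonzero $\Phi$ whose tuple $(p_{\mathbf e,\mathbf j})$ has height $O(\eta D)$.

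\smallskip\noindent{\bf Step 4.} {\it Vanishing at $\xi$.}

With products taken componentwise, write
\[
\xi^{-\mathbf d}\,\Phi\bigl(\xi(1+Z)\bigr)=\sum_\tau f_\tau Z^\tau .
\]
We first estimate $f_\tau$ at $v_0$. Consider the polydisc whose radii are the absolute values of the coordinates of $\xi$, raised to the power $\sqrt\eta$. The coefficients of $g_b$ are at most $\exp(O(\eta N_b))$ in absolute value. So, by (c), we have $|g_b-1|\le1/2$ on this polydisc when $\eta$ is small. Hence $\Phi$ is holomorphic there and bounded by $\exp(O(\eta D))$.

By Cauchy's inequality, the coefficient of $X^{\mathbf e}$ in $\Phi$ is at most $\exp(O(\eta D)+\sqrt\eta\,w(\mathbf e))$ in absolute value. It vanishes when $w(\mathbf e)<\Theta$. For $Z$ in the unit polydisc we therefore have
\[
\bigl|\Phi(\xi(1+Z))\bigr|\le\exp\bigl(O(\eta D)-(1-2\sqrt\eta)\Theta\bigr)\sum_{\mathbf e\ge0}2^{|\mathbf e|}\exp\bigl(-\sqrt\eta\,w(\mathbf e)\bigr).
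\]
The last sum is $O(1)$, since each variable has weight at least $\delta/\eta$. A second use of Cauchy's inequality gives
\begin{equation}\label{atv0}
\log\|f_\tau\|_{v_0}\le-3\mu\epsilon mD+O(\sqrt\eta\,D).
\end{equation}

We turn to the other places. Put $\tilde g_b(Z_b)=g_b(\xi_b(1+Z_b))/g_b(\xi_b)$. This polynomial has constant term $1$ and height $O(N_b)$. We have
\[
\rho_i\bigl(\xi(1+Z)\bigr)=\rho_i(\xi)\prod_b\tilde g_b(Z_b)^{1/q},
\]
where $b$ runs over the blocks of the $i$-th term. By hypothesis $\rho_i(\xi)\in K$. Its $q$-th power is $\prod g_b(\xi_b)$, so its height is $O(\eta D)$.

Let $\sigma>0$, and suppose that $\sum_b|\tau_b|/d_b\le\sigma$. Then $\sum_b|\tau_b|N_b\le2\sigma D$. We have
\[
f_\tau=\sum p_{\mathbf e,\mathbf j}\,\xi^{\mathbf e-\mathbf d}\,u_{\mathbf e,\mathbf j},
\]
where $u_{\mathbf e,\mathbf j}\in K$ is the coefficient of $Z^\tau$ in $(1+Z)^{\mathbf e}\rho^{\mathbf j}(\xi(1+Z))$. By Lemma \ref{taylor} and \eqref{negligible}, the tuple $(u_{\mathbf e,\mathbf j})$ has height $O((\eta+\sigma)D)$. Using \eqref{balanced}, we get
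\begin{equation}\label{elsewhere}
\sum_{v\ne v_0}\log\|f_\tau\|_v\le\mu\epsilon mD+O\bigl((\eta+\sigma)D\bigr).
\end{equation}
Fix $\sigma$ sufficiently small, independently of $\eta$. For small $\eta$, the right-hand sides of \eqref{atv0} and \eqref{elsewhere} have negative sum. The product formula then forces $f_\tau=0$. In other words,
\begin{equation}\label{index}
\partial^\tau\Phi(\xi)=0\qquad\text{whenever}\quad\sum_b|\tau_b|/d_b\le\sigma .
\end{equation}

\smallskip\noindent{\bf Step 5.} {\it Conclusion.}

For an $m$-tuple $\zeta$ of $q$-th roots of unity, let $\Phi_\zeta$ be obtained from $\Phi$ by replacing each $\rho_i$ by $\zeta_i\rho_i$. It is holomorphic at $\xi$. It is nonzero by the linear independence noted in Step 2. Put $P=\prod_\zeta\Phi_\zeta$.

By symmetry, $P$ is a polynomial over $K$ in $X$ and $\rho_1^q,\dots,\rho_m^q$. So it is a nonzero element of $K[X]$. Its degree in the block $b$ is at most $c_3d_b$, where $c_3$ is an integer independent of $\eta$. Its height is $O(\eta D)$. By Leibniz's rule, \eqref{index} holds with $P$ in place of $\Phi$.

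For small $\eta$, by \eqref{negligible}, Proposition \ref{productthm} applies with the degrees $c_3d_b$ and with $\sigma/c_3$ in place of $\sigma$. It shows that some $\xi_b$ is a zero of a nonzero polynomial over $K$ of degree $O(1)$ and of height
\[
O(\eta D/d_b)=O(\eta N_b).
\]
This contradicts Lemma \ref{generic} when $\eta$ is small and the terms are far enough out.
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{sec-structure}

In this section, $G$ is as in Theorem \ref{structure}. A \emph{character} is a homomorphism from a subgroup of $\Z^r$ to $\overline{\Q}^*$. Thus a simple multi-recurrence is a linear combination of characters of $\Z^r$.

We shall use the following observation twice. Finitely many characters generate a torsion-free group once they are restricted to a suitable subgroup of finite index. Since distinct characters are linearly independent, the linear combinations of the elements of this torsion-free group form a Laurent polynomial ring, which has unique factorization.

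\begin{lem}\label{sequence}
Fix $q$. Consider an infinite sequence of solutions of \eqref{main} with distinct $\n$, such that $G_J(\n)\ne0$ for all $J$. Then infinitely many of these $\n$ lie in one $q$-special coset.
\end{lem}

\begin{proof}
We pass to subsequences freely. We may assume that $n_1\le\dots\le n_r$, and that there are integers $0\le r_0<r_1<\dots<r_\ell=r$ with the following properties:
\begin{itemize}
\item the indices $n_1,\dots,n_{r_0}$ are constant;
\item the numbers $N_a=n_{r_a}$ $(1\le a\le\ell)$ satisfy (a);
\item $n_i\gg N_a$ for $r_{a-1}<i\le r_a$.
\end{itemize}
With the notation \eqref{Ai}, put $B_a=A_{r_a}$. These are simple multi-recurrences which do not vanish on our sequence, and $B_0$ is constant on it. We have
\begin{equation}\label{telescoping}
G(\n)=c_0B_0\,\alpha_1^{n_1}\cdots\alpha_r^{n_r}\prod_{a=1}^{\ell}\frac{B_a}{B_{a-1}} .
\end{equation}
We shall write each quotient as $g_a(\xi_a)$, with data as in Section \ref{sec-roots}. If $B_a-B_{a-1}$ has no terms, the quotient is $1$ and we omit it.

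Fix $a$. Each term of $B_a-B_{a-1}$ is a product of three factors. The first is a constant. The second is a character in the indices $n_i$ with $i\le r_{a-1}$. The third is a character
\begin{equation}\label{psi}
\psi(\n)=\prod_{r_{a-1}<i\le r_a}(\alpha_{li}/\alpha_i)^{n_i}
\end{equation}
in which at least one of the ratios has absolute value less than $1$. The first two factors have height $o(N_a)$, and so has $B_{a-1}$ by \eqref{steps}.

Let $\mathcal X$ be the group generated by the characters \eqref{psi}. By a diagonal argument, we may assume that the finite limits
\[
\lambda(\psi)=\lim\frac{\h(\psi(\n))}{N_a},\qquad\omega(\psi)=\lim\frac{-\log|\psi(\n)|}{N_a}
\]
exist for every $\psi\in\mathcal X$. The set $\mathcal X_0$ on which $\lambda$ vanishes is a subgroup, and $\mathcal X/\mathcal X_0$ is torsion-free. By Liouville's inequality, $\omega$ induces a homomorphism on $\mathcal X/\mathcal X_0$. It is positive on each of the characters \eqref{psi}, so the rank $k_a$ of $\mathcal X/\mathcal X_0$ is positive.

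Finitely many vectors in the open half-space $\omega>0$ lie in a simplicial cone spanned by a rational basis taken from the same half-space. Indeed, rescale them into the hyperplane $\omega=1$, enclose them in the interior of a simplex there, and perturb its vertices to rational vectors. After scaling this basis, we obtain a basis $\mathbf v_1,\dots,\mathbf v_{k_a}$ of $(\mathcal X/\mathcal X_0)\otimes\Q$ with $\omega(\mathbf v_j)>0$, in which each character \eqref{psi} has nonnegative integer coordinates.

Take $M\ge1$ such that each $M\mathbf v_j$ is the class of some $\psi_j\in\mathcal X$. Choose characters $\theta_j$ of $\Z^r$ with $\theta_j^M=\psi_j$, and put
\[
\xi_a=(\theta_1(\n),\dots,\theta_{k_a}(\n)).
\]
Conditions (c) and (d) hold by construction. Each character \eqref{psi} equals $\psi_0(\n)\,\xi_a^{\mathbf e}$, where $\mathbf e\ge0$ is nonzero and $\psi_0^M\in\mathcal X_0$. Therefore $B_a/B_{a-1}=g_a(\xi_a)$, with
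\[
g_a(X_a)=1+\frac1{B_{a-1}}\sum_{\mathbf e\ne0}F_{a,\mathbf e}(\n)\,X_a^{\mathbf e}.
\]
Here the sum is over a fixed finite set, and the $F_{a,\mathbf e}$ are fixed simple multi-recurrences whose values have height $o(N_a)$. So (b) holds as well.

Let $K$ be a number field containing the coefficients and the values of all the characters above. Enlarge it to contain all $q$-th roots of $\pm1$, of $c_0B_0$, of the $\alpha_i$ and of the primes in $\mathcal S$. By \eqref{main} and \eqref{telescoping}, we have $\rho(\xi)\in K$. Proposition \ref{roots} shows that $\rho$ is a polynomial for all but finitely many terms. (If all the quotients were omitted, then $\rho=1$.)

The degree of $\rho$ is bounded, and its coefficients are fixed polynomials over $\Q$ in the coefficients of the $g_a$. Substituting in \eqref{telescoping}, we find simple multi-recurrences $R_1$ and $R_2$ such that
\[
G(\n)R_2(\n)^q=R_1(\n)^q,\qquad R_2(\n)\ne0,
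\]
for infinitely many of our $\n$. Here $R_2$ is a product of powers of the $B_a$.

By Proposition \ref{laurent}, infinitely many of these $\n$ lie in a coset on which $GR_2^q=R_1^q$ identically. Split this coset into finitely many smaller ones, as in the observation above, and keep one which still contains infinitely many of them. On it, the identity holds in a Laurent polynomial ring, with $R_2\ne0$. By unique factorization $R_2$ divides $R_1$, so the coset is $q$-special.
\end{proof}

\begin{lem}\label{fixedq}
Fix $q$. The $\n$ which occur in solutions of \eqref{main} and satisfy $G_J(\n)\ne0$ for all $J$ lie in finitely many $q$-special cosets.
\end{lem}

\begin{proof}
The $q$-special cosets can be listed as $\mathcal C_1,\mathcal C_2,\dots$, and every single point is among them. If the assertion fails, choose for each $\nu$ such an $\n$ outside $\mathcal C_1\cup\dots\cup\mathcal C_\nu$. This sequence has infinitely many distinct members, and each $q$-special coset contains only finitely many of them. This contradicts Lemma \ref{sequence}.
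\end{proof}

Theorem \ref{structure} now follows. Theorem \ref{exponent} leaves finitely many values of $q$, and Lemma \ref{fixedq} applies to each of them.

\begin{proof}[Proof of Corollary \ref{cor-binomials}]
By Corollary \ref{cor-product}, we may fix $q$. Let $G$ be the left-hand side of the equation. At a solution none of its factors vanishes, so no $G_J$ does. By Lemma \ref{fixedq}, it suffices to show that a $q$-special coset containing a solution $\n$ is a point.

Suppose that it contains $\n+\Z\mathbf v$ with $\mathbf v\ne0$. Then, for a simple multi-recurrence $R$,
\[
\prod_{i=1}^r\bigl(a_i^{n_i}a_i^{v_it}+b_i\bigr)=R(\n+t\mathbf v)^q\qquad(t\in\Z).
\]
After replacing $\mathbf v$ by a multiple, we may read this as an identity in a Laurent polynomial ring, in which $t\mapsto a_i^{v_it}$ is a monomial $Y^{\mathbf e_i}$.

The factors with $v_i=0$ are nonzero constants. For $v_i\ne0$, let $\mathbf e_i'$ be the primitive vector in the direction of $\mathbf e_i$. Up to a constant, the $i$-th factor is a product of distinct primes of the form $Y^{\mathbf e_i'}-c$ with $c\ne0$. Different $i$ give non-associated primes, because the $a_i$ are pairwise multiplicatively independent. So some prime divides the left-hand side exactly once, which is impossible.
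\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sigma}]
Let $n=p_1^{m_1}\cdots p_r^{m_r}>1$. If $\sigma(n)=y^q$, then
\[
\prod_{i=1}^r\bigl(p_i^{m_i+1}-1\bigr)=y^q\prod_{i=1}^r(p_i-1),
\]
and Corollary \ref{cor-binomials} applies.
\end{proof}

\section{Open problems}

The proof of Proposition \ref{roots} compares many hypothetical solutions. It therefore gives no bound for any one of them, although the bound for $q$ is effective.

\begin{prob}
Bound $n_1,\dots,n_r$ effectively in Corollary \ref{cor-binomials}.
\end{prob}

Our decomposition needs one term which dominates whenever all the indices are large. A sum of two recurrences has no such term. The method gives nothing when the two summands have nearly the same size and their dominant roots are multiplicatively independent.

\begin{prob}
Let $U^{(1)}$ and $U^{(2)}$ be linear recurrences of integers with multiplicatively independent dominant roots. Bound $q$ for the solutions of $U^{(1)}_m+U^{(2)}_n=y^q$ in which $m$ and $n$ are both large.
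\end{prob}

\end{document}
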